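\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem*{definition}{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}

\title{Periodic flats in thin subgroups of split simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} Let $\Delta$ be a lattice of the positive diagonal subgroup of $\SL(n,\RR)$, $n\geq3$. We prove that either every Zariski dense group containing $\Delta$ acts minimally on the flag variety, or $\Delta$ is virtually generated by homologies. In the second case $\Delta$ lies in a discrete Zariski dense free product $\Delta*\ZZ$ which does not act minimally. In types $B_r$ and $G_2$ such a free product exists for every $\Delta$. Every lattice of a split simple group of rank $r\geq 2$ without diagram automorphism contains a thin subgroup $\ZZ^r*\ZZ$ with a periodic flat.

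\section{Introduction}

Let $G$ be the identity component of the group of real points of an absolutely almost simple $\RR$-split algebraic group of rank $r\geq2$. Let $A$ be the identity component of a maximal split torus and $\FF$ the Furstenberg boundary. A subgroup of $G$ has a {\it periodic flat} if it contains a lattice of a conjugate of $A$. Lattices of $G$ have periodic flats \cite{PR} and act minimally on $\FF$ \cite{Mostow}. We ask how close to a lattice a Zariski dense group with a periodic flat has to be.

The best known instance is Kapovich's question whether $\SL(3,\ZZ)$ contains $\ZZ^2*\ZZ$ \cite[Problem 3.3]{KDK}. Soifer \cite{Soifer} found discrete copies of $\ZZ^2*\ZZ$ in $\SL(3,\RR)$, and his argument applies inside many lattices (see \cite{DKT}). Douba, Kubrak and Tsouvalas \cite{DKT} found such copies in every lattice of $\SL(3,k)$, for $k$ a nonarchimedean local field. In the opposite direction, Dey and Hurtado \cite[Theorem 1.4]{DH} proved that a Zariski dense subgroup of $\SL(3,\ZZ)$ containing $\ZZ^2$ acts minimally on $\FF$. They point out that in the known real examples the group $\ZZ^2$ is {\it supersingular}: it is generated by two singular elements whose product is also singular. These results leave the following question open.

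\begin{question}\label{question}
Which lattices $\Delta$ of $A$ are contained in a Zariski dense subgroup of $G$ that does not act minimally on $\FF$?
\end{question}

We answer it for $\SL(n,\RR)$ and for the groups of types $B_r$ and $G_2$. Call an element $g$ of $G$ a {\it partner} of $\Delta$ if $g$ has infinite order and the group $\langle\Delta,g\rangle$ is the free product $\Delta*\langle g\rangle$, is quasi-isometrically embedded in $G$, is Zariski dense, and does not act minimally on $\FF$. Such a group is discrete and has infinite covolume. In $\SL(n,\RR)$ we take for $A$ the positive diagonal group. A {\it homology} is a non-trivial element of $A$ having $n-1$ equal diagonal entries.

\begin{theorem}\label{typeA}
Let $G=\SL(n,\RR)$ with $n\geq3$, and let $\Delta$ be a lattice of $A$. The following conditions are equivalent:\\
\indent 1) some Zariski dense subgroup of $G$ containing $\Delta$ does not act minimally on $\FF$,\\
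\indent 2) the homologies in $\Delta$ generate a subgroup of finite index,\\
\indent 3) $\Delta$ has a partner in every lattice of $G$.
\end{theorem}

For two other types there is no condition on $\Delta$.

\begin{theorem}\label{typeB}
Let $G$ be of type $B_r$ ($r\geq2$) or $G_2$. Then every lattice of $A$ has a partner in every lattice of $G$.
\end{theorem}

For instance, every periodic flat of $\mathrm{Sp}(4,\ZZ)$ is a periodic flat of a {\it thin} subgroup, that is, of a Zariski dense subgroup of infinite index. If we are free to choose the flat, we can treat more groups.

\begin{theorem}\label{lattices}
Let $G$ be of type $B_r$, $C_r$, $G_2$, $F_4$, $E_7$ or $E_8$. Then every lattice of $G$ contains a lattice $\Delta$ of a conjugate of $A$ together with a partner of $\Delta$. In particular it has an undistorted thin subgroup isomorphic to $\ZZ^r*\ZZ$.
\end{theorem}

\begin{remarks}
1) The matrices $(2^a3^b)^{-1/3}\,\diag(2^a,3^b,1)$, with $a,b\in\ZZ$, form a lattice satisfying condition 2) of Theorem \ref{typeA}. None of its subgroups of finite index is supersingular. So supersingularity is not needed for a discrete $\ZZ^2*\ZZ$ in $\SL(3,\RR)$.\\
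2) We do not decide Kapovich's question. Nor do we decide whether a finitely generated discrete subgroup of $\SL(n,\RR)$ acting minimally on $\FF$ must be a lattice (see \cite[Question 1.1]{DH}). For types $C_r$ ($r\geq3$), $D_r$ ($r\geq 4$), $E_r$ and $F_4$ we obtain only a sufficient condition in Question \ref{question} (Proposition \ref{rational}).
\end{remarks}

Let $F$ be a totally real number field and $L\subset\RR$ a quadratic extension of $F$ with exactly two real embeddings. Let $h$ be a non-degenerate Hermitian form on $L^n$ which is definite at all complex places. A lattice of $\SL(n,\RR)$ is {\it of Hermitian type} if, up to an automorphism of $\SL(n,\RR)$, it is commensurable with such a group $\mathrm{SU}(h,\mathcal O_L)$.

\begin{corollary}\label{corollary}
Let $\Lambda$ be a lattice of $\SL(n,\RR)$, $n\geq3$. If $\Lambda$ is of Hermitian type, it has an undistorted thin subgroup $\ZZ^{n-1}*\ZZ$ with a periodic flat. Otherwise, and in particular if $\Lambda=\SL(n,\ZZ)$, every Zariski dense subgroup of $\Lambda$ with a periodic flat acts minimally on $\FF$.
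\end{corollary}

Section 2 collects the facts we need on Zariski dense subgroups. In Section 3 we express condition 2) by means of a graph. Partners are constructed in Section 4, where Theorems \ref{typeB} and \ref{lattices} are proved. The proofs of Theorem \ref{typeA} and Corollary \ref{corollary} are completed in Section 5.

\section{Properties of Zariski dense subgroups}

A loxodromic element $\gamma$ of $G$ has an attracting point $\gamma^+$ and a repelling point $\gamma^-$ in $\FF$. We use the following result \cite[\S3.6]{Benoist}.

\begin{theorem}[Benoist]\label{benoist}
Let $\Gamma$ be a Zariski dense subgroup of $G$. There is a unique minimal non-empty closed $\Gamma$-invariant subset $L_\Gamma$ of $\FF$. It is Zariski dense, and the pairs $(\gamma^+,\gamma^-)$, for $\gamma$ loxodromic in $\Gamma$, form a dense subset of $L_\Gamma\times L_\Gamma$.
\end{theorem}

If $\Gamma$ is a lattice of $G$, then $L_\Gamma=\FF$.

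\begin{lemma}\label{zariski}
Let $\Delta$ be a lattice of $A$, $\Lambda$ a lattice of $G$ and $O$ a non-empty open subset of $\FF$. There is a loxodromic element $\gamma$ of $\Lambda$, with $\gamma^+$ and $\gamma^-$ in $O$, such that $\langle\Delta,\gamma^N\rangle$ is Zariski dense for every $N\geq1$.
\end{lemma}

\begin{proof}
Let $\fa\subset\mathfrak g$ be the Lie algebras of $A$ and $G$. A subalgebra containing $\fa$ is the sum of $\fa$ and of some root spaces, so there are finitely many of them. If such a subalgebra $\mathfrak h$ is proper, the condition $\Ad(h)\fa\subset\mathfrak h$ defines a proper algebraic subset of $G$, because the conjugates of $\fa$ span $\mathfrak g$. Pairs of opposite flags form a dense open subset of $\FF\times\FF$, identified with the quotient of $G$ by the centralizer of $A$. By Theorem \ref{benoist} we can therefore find a loxodromic $\gamma\in\Lambda$, with $\gamma^\pm\in O$, whose centralizer $\Ad(h)\fa$ in $\mathfrak g$ lies in none of these proper subalgebras.

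Let $H$ be the identity component of the Zariski closure of $\langle\Delta,\gamma^N\rangle$. A character trivial on $\Delta$ is trivial on $A$, so $H$ contains $A$. Some positive power of $\gamma$ lies in $H$, and hence in a maximal torus of $H$. This torus has dimension $r$ and the power of $\gamma$ is regular, so the Lie algebra of the torus is spanned by $\Ad(h)\fa$. The Lie algebra of $H$ thus contains both $\fa$ and $\Ad(h)\fa$, and cannot be proper.
\end{proof}

\section{Dense roots and homologies}

In this section $G=\SL(n,\RR)$ with $n\geq3$. For $a=\diag(a_1,\dots,a_n)$ in $A$, put $\chi_{ij}(a)=a_i/a_j$. The image of a lattice of $A$ under $\chi_{ij}$ is either discrete or dense in $\RR_{>0}$.

\begin{definition}
The {\it graph} of a lattice $\Delta$ of $A$ has vertices $1,\dots,n$. Two vertices $i\neq j$ are joined when $\chi_{ij}(\Delta)$ is dense in $\RR_{>0}$.
\end{definition}

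\begin{lemma}\label{graph}
The graph of $\Delta$ is disconnected if and only if the homologies in $\Delta$ generate a subgroup of finite index.
\end{lemma}

\begin{proof}
Let $A_i$ be the one-parameter subgroup of $A$ on which all entries other than the $i$-th are equal. The map $(\chi_{1n},\dots,\chi_{n-1,n})$ identifies $A$ with $\RR_{>0}^{n-1}$ and sends $A_1,\dots,A_{n-1}$ to the coordinate axes.

Suppose that the homologies generate a subgroup of finite index. Each $\Delta\cap A_i$ is cyclic, so at least $n-1$ of these groups are non-trivial, say those with $i<n$. They generate a subgroup of finite index in $\Delta$, on which every $\chi_{in}$ has cyclic image. Hence the vertex $n$ is isolated.

Conversely, suppose first that a vertex, say $n$, is isolated. Then $\Delta$ has finite index in the lattice $\prod_{i<n}\chi_{in}(\Delta)$, and so it meets every coordinate axis non-trivially.

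It remains to treat a partition $\{1,\dots,n\}=I\sqcup J$, with $|I|,|J|\geq2$, such that no edge joins $I$ to $J$. The lattice $\log\Delta$ gives $\fa$ a rational structure. For $i\in I$ and $j\in J$, the linear form $\log\chi_{ij}$ can be written $c_{ij}m_{ij}$, with $m_{ij}$ a rational form and $c_{ij}$ a non-zero real number. For $i\neq i'$ in $I$ and $j\neq j'$ in $J$ we have
$$c_{ij}m_{ij}+c_{i'j'}m_{i'j'}-c_{ij'}m_{ij'}-c_{i'j}m_{i'j}=0.$$
Up to a scalar, this is the only linear relation between these four rational forms, so its coefficients have rational ratios. All the $c_{ij}$ are therefore rational multiples of one number. Every root is an integral combination of the forms $\log\chi_{ij}$ with $i\in I$ and $j\in J$. It follows that the graph has no edge, and the previous case applies.
\end{proof}

\section{Free products}

We return to a general group $G$. Let $V$ be a non-trivial irreducible algebraic representation of $G$, with a Euclidean norm for which the weight spaces are orthogonal. The stabilizer of a point $\xi$ of $\FF$ fixes a unique line in $V$ and a unique line in $V^*$. Let $v_\xi$ and $f_\xi$ be unit vectors on these lines. For a lattice $\Delta$ of $A$, consider the compact set
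$$K=\overline{\{\delta/\|\delta\|\;:\;\delta\in\Delta,\ \delta\neq1\}}\subset\mathrm{End}(V).$$
The weights of $V$ span $\fa^*$ and have sum zero. Hence there is $\kappa>0$ such that
\begin{equation}\label{growth}
\log\|\delta\|\geq\kappa|\delta|\qquad(\delta\in\Delta),
\end{equation}
where $|\cdot|$ is a word length.

The next statement is a form of the ping-pong lemma. The norm estimate in its proof is standard; compare the proposition on undistorted free products in \cite{DKT}.

\begin{proposition}\label{pingpong}
Suppose that some $\xi\in\FF$ satisfies $f_\xi(Tv_\xi)\neq0$ for all $T\in K$. Then $\Delta$ has a partner in every lattice $\Lambda$ of $G$.
\end{proposition}

\begin{proof}
By compactness there are $c>0$ and an open neighborhood $O$ of $\xi$ such that
$$|f_\eta(\delta v_{\eta'})|\geq c\|\delta\|\qquad(\eta,\eta'\in O,\ \delta\in\Delta,\ \delta\neq1).$$
Take $\gamma$ as in Lemma \ref{zariski}, and put $v_\pm=v_{\gamma^\pm}$ and $f_\pm=f_{\gamma^\mp}$. Let $\lambda_\pm$ be the dominant eigenvalue of $\gamma^{\pm1}$ on $V$, and let $\lambda=\min|\lambda_\pm|>1$. For an integer $m$ of sign $\epsilon$,
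\begin{equation}\label{rankone}
\gamma^m=\frac{\lambda_\epsilon^{|m|}}{f_\epsilon(v_\epsilon)}\,(v_\epsilon\otimes f_\epsilon+R_m),
\end{equation}
where $\|R_m\|\to0$ as $|m|\to\infty$.

Since $r\geq2$, the Weyl orbit of the highest weight has at least three elements. So $\gamma$ fixes a flag $\eta_0$ such that $v_0=v_{\eta_0}$ is proportional to neither $v_+$ nor $v_-$. We have $f_+(v_0)=0$. Choose $0<\rho\leq\min(c,1)/2$ so small that the line $\RR v_0$ misses the set
$$B=\{v_\epsilon+u\;:\;\epsilon=\pm,\ \|u\|\leq\rho\}.$$
For $x\in B$ and $\delta\neq1$ in $\Delta$,
\begin{equation}\label{transverse}
|f_\pm(\delta x)|\geq\tfrac c2\|\delta\|\geq\tfrac c4\|\delta x\|.
\end{equation}
Choose $N$ such that $\frac c2\lambda^{N/2}\geq1$ and $\|R_m\|\leq c\rho/4$ for $|m|\geq N$. By (\ref{rankone}) and (\ref{transverse}), whenever $|m|\geq N$, $\delta\neq1$ and $x\in B$,
\begin{equation}\label{step}
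\gamma^m\delta x=tx'\quad\text{with}\quad x'\in B\quad\text{and}\quad|t|\geq\lambda^{|m|/2}\|\delta\|.
\end{equation}
We claim that $g=\gamma^N$ is a partner.

Let $w=g^{m_k}\delta_k\cdots g^{m_1}\delta_1$, with all $m_i\neq0$ and all $\delta_i\neq1$. Iterating (\ref{step}) gives
$$\|w\|\geq\|wv_+\|\geq\tfrac12\prod_{i=1}^k\lambda^{N|m_i|/2}\|\delta_i\|.$$
A non-trivial reduced word of the abstract free product $\Delta*\langle g\rangle$ takes this form after multiplication, if necessary, by $g$ on the left and by a fixed non-trivial element of $\Delta$ on the right. With (\ref{growth}), we obtain constants $\kappa'>0$ and $C$ such that $\log\|w\|\geq\kappa'|w|-C$ for all $w$ in the free product. The natural map to $G$ is therefore a quasi-isometric embedding. Its kernel is finite, hence trivial, since the free product is torsion free. Its image $\Gamma$ is Zariski dense by the choice of $\gamma$.

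Finally, $g$ fixes the line $\RR v_+$. By (\ref{step}), every line in the $\Gamma$-orbit of $\RR v_+$ meets $B$, or meets $\delta B$ for some $\delta\neq1$. By (\ref{transverse}), every line in the closure of this orbit meets $B$ or is spanned by a vector $y$ with $|f_+(y)|\geq\frac c4\|y\|$. This excludes $\RR v_0$. So $\eta_0$ is not in the closure of $\Gamma\gamma^+$, and the action on $\FF$ is not minimal.
\end{proof}

We apply this criterion in three situations. In the first, signs take care of the dense roots and a generic choice takes care of the discrete ones.

\begin{proposition}\label{disconnected}
Let $G=\SL(n,\RR)$, $n\geq3$. If the graph of $\Delta$ is disconnected, then $\Delta$ has a partner in every lattice of $G$.
\end{proposition}

\begin{proof}
Take $V=\RR^n$. For a flag $\xi=(\xi_1\subset\dots\subset\xi_{n-1})$, the vector $v_\xi$ spans $\xi_1$ and the form $f_\xi$ has kernel $\xi_{n-1}$. Let $I\sqcup J$ be a partition of the vertices into two non-empty sets with no edge between them. Let $\Omega$ be the set of flags for which, after a choice of signs, all coordinates of $v_\xi$ are positive, while those of $f_\xi$ are positive on $I$ and negative on $J$. These signs are compatible with $f_\xi(v_\xi)=0$, so the open set $\Omega$ is non-empty.

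An element of $K$ is a matrix $T=\diag(t_1,\dots,t_n)$ with $t_i\geq0$ and $\max t_i=1$. It is not scalar, because $\Delta$ is discrete. If its support $\{i:t_i\neq0\}$ lies in $I$ or in $J$, then $f_\xi(Tv_\xi)\neq0$ for all $\xi\in\Omega$, since the non-zero terms of this sum have the same sign.

Suppose that the support meets both $I$ and $J$. For $i\in I$ and $j\in J$ in the support, $t_i/t_j$ belongs to the closed countable group $\chi_{ij}(\Delta)$. These ratios and the support determine $T$, so there are only countably many such $T$. For each of them, the condition $T\xi_1\subset\xi_{n-1}$ defines a proper algebraic subset of $\FF$. By Baire's theorem some $\xi\in\Omega$ avoids all these subsets, and Proposition \ref{pingpong} applies.
\end{proof}

In the second situation, a zero weight lets us give all the other terms the same sign. This positivity is familiar from convexity in pseudo-Riemannian hyperbolic spaces (see \cite{DGK1}, and \cite{DGK2} for free products of groups preserving convex sets).

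\begin{proof}[Proof of Theorem \ref{typeB}]
Let $V$ be the representation of dimension $2m+1$, where $m=r$ in type $B_r$ and $m=3$ in type $G_2$. Its weights $\pm s_1,\dots,\pm s_m,0$ have multiplicity one. In suitable weight coordinates, $G$ preserves the form
$$\langle v,v'\rangle=\sum_{i=1}^m(x_iy_i'+y_ix_i')-zz',$$
and it acts transitively on the isotropic lines. The vector $v$ with $x_i=y_i=1$ and $z=\sqrt{2m}$ is isotropic. It is therefore proportional to some $v_\xi$, and $f_\xi$ is proportional to $\langle\cdot,v\rangle$. For $\delta\in\Delta$ we have $\log\|\delta\|=\max_i|s_i(\log\delta)|$, so that
$$\langle\delta v,v\rangle=2\sum_{i=1}^m\big(\cosh s_i(\log\delta)-1\big)\geq\|\delta\|\,\big(1-\|\delta\|^{-1}\big)^2.$$
By (\ref{growth}), $\langle Tv,v\rangle\geq(1-e^{-\kappa})^2$ for all $T\in K$. We conclude by Proposition \ref{pingpong}.
\end{proof}

The third situation is the analogue, for every $G$, of the supersingular case.

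\begin{proposition}\label{rational}
Suppose there is $\varepsilon>1$ such that $\alpha(\Delta)\subset\varepsilon^\ZZ$ for every root $\alpha$. Then $\Delta$ has a partner in every lattice of $G$.
\end{proposition}

\begin{proof}
Take $V=\mathfrak g$, with Killing form $\langle\cdot,\cdot\rangle$. Then $f_\xi$ is proportional to $\langle\cdot,v_\xi\rangle$, and the lines $\RR v_\xi$ are the conjugates of the long root spaces. An element $T$ of $K$ acts by a scalar $t_\alpha$ on each root space and by a scalar $t_0$ on $\fa$. These scalars belong to $\varepsilon^\ZZ\cup\{0\}$, so $K$ is countable. By Baire's theorem and Proposition \ref{pingpong}, it is enough to show that, for each $T\in K$, the algebraic condition $\langle Tv_\xi,v_\xi\rangle=0$ fails for some $\xi$.

For $\delta\in A$ we have $\|\delta\|=\theta(\delta)$ for some long root $\theta$. Passing to the limit, we find a long root $\theta$ with $t_\theta=1$ and $t_{-\theta}=t_0^2$. Moreover $t_0<1$ by (\ref{growth}). Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple attached to $\theta$, and put $v=\Ad(\exp f)e=e-h-f$. This vector is proportional to some $v_\xi$. Since $\langle h,h\rangle=2\langle e,f\rangle$,
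$$\langle Tv,v\rangle=-(t_\theta+t_{-\theta}-2t_0)\langle e,f\rangle=-(1-t_0)^2\langle e,f\rangle\neq0.$$
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lattices}]
Let $\Lambda$ be a lattice of $G$. It suffices to find in $\Lambda$ a conjugate of a group $\Delta$ as in Proposition \ref{rational}. For this purpose we may pass to the adjoint group and to commensurable lattices. By Margulis' arithmeticity theorem \cite{Margulis}, we may then assume that $\Lambda$ is commensurable with $\mathbf H(\mathcal O_F)$. Here $F$ is totally real, and $\mathbf H$ is an adjoint absolutely simple $F$-group which is split at one real place $v_0$ and compact at the others.

We use three classical facts \cite[Chapter 6]{PlR}:\\
- the group $\mathbf H$ is quasi-split at almost all places, hence split there, as it has no diagram automorphism;\\
- over a $p$-adic field $k$, an inner form of a split group is determined by its class in $H^2(k,Z)$, where $Z$ is the center of the simply connected cover;\\
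- an inner form of a split adjoint group over a number field is split if it is split at every place.\\
For our types $Z$ is trivial or equal to $\mu_2$, so a class in $H^2(k,Z)$ vanishes over every quadratic field extension of $k$. By weak approximation, choose a quadratic field extension $L/F$ in which $v_0$ splits, and in which no place where $\mathbf H$ is non-split does. Then $\mathbf H$ splits over $L$.

Let $\sigma$ generate the Galois group of $L/F$. The restriction of scalars from $L$ to $F$ of the flag variety is rational, so its $F$-points are Zariski dense. Hence there is a Borel subgroup $\mathbf B$ over $L$ which is opposite to $\sigma\mathbf B$. The maximal torus $\mathbf T=\mathbf B\cap\sigma\mathbf B$ is defined over $F$. It is split over $L$, and thus at $v_0$. On its character group $X$, the element $\sigma$ exchanges positive and negative roots. Since there is no diagram automorphism, $\sigma$ acts by $-1$. Thus $\mathbf T(F)=\mathrm{Hom}(X,L^1)$, where $L^1$ is the group of elements of relative norm one.

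Exactly one infinite place of $F$ splits in $L$. By Dirichlet's theorem, $L^1$ contains a unit $\varepsilon$ of infinite order, and we may assume that $\varepsilon>1$ in a real embedding above $v_0$. The group $\mathrm{Hom}(X,\varepsilon^\ZZ)$ is a lattice in a conjugate of $A$, and all roots map it into $\varepsilon^\ZZ$. In any $F$-representation its elements are simultaneously diagonalizable over $L$, with units as eigenvalues, so they have bounded denominators. A subgroup of finite index therefore lies in $\Lambda$.
\end{proof}

\section{Minimal actions}

In this section $G=\SL(n,\RR)$. For $1\leq k\leq n-1$, the {\it $k$-circle} of a flag $\xi$ is the set of flags which agree with $\xi$ in every dimension other than $k$.

Step 2 below uses the density of the values of a root to fill an arc. This device comes from isolation theorems for diagonal actions \cite{CSD,LW}; it is applied to a boundary circle in the proof of \cite[Theorem 1.2]{Ferte}. An arc alone does not force minimality, as Proposition \ref{disconnected} shows. The role of Step 1 is to select an arc which the group expands.

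\begin{proposition}\label{connected}
If the graph of $\Delta$ is connected, then every Zariski dense subgroup $\Gamma$ containing $\Delta$ acts minimally on $\FF$.
\end{proposition}

\begin{proof}
Let $(e_1,\dots,e_n)$ be the standard basis. By Theorem \ref{benoist}, there is a loxodromic $\gamma\in\Gamma$ such that all Pl\"ucker coordinates of all the subspaces of the flag $x=\gamma^-\in L_\Gamma$ are non-zero. Fix $k$. We show in three steps that $L_\Gamma$ contains the $k$-circle of $\gamma^+$.

\medskip\noindent
\underline{Step 1:} {\it Choice of an edge.} Let $p=\sum_{|I|=k}p_Ie_I$ represent $x_k$ in $\bigwedge^k\RR^n$, and let $q$ represent $x_{n-k}$. Define $\ell_I$ by $e_I\wedge q=\ell_I\,e_1\wedge\dots\wedge e_n$. The numbers $c_I=p_I\ell_I$ are all non-zero. Both $x_k$ and $x_{n-k}$ contain $x_1$, so $p\wedge q=0$, that is,
$$\sum_{|I|=k}c_I=0.$$
Hence the sign of $c_I$ is not constant. The transpositions along the edges of a connected graph generate the symmetric group, which is transitive on the sets $I$. So there are two sets $I$ and $J$, exchanged by the transposition along an edge, with $c_Ic_J<0$. Reordering the basis changes the $c_I$ only by a common sign. We may therefore assume that this edge is $\{k,k+1\}$ and that
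$$I=\{1,\dots,k\},\qquad J=\{1,\dots,k-1,k+1\}.$$

\noindent
\underline{Step 2:} {\it An arc in $L_\Gamma$.} Let $E_m$ be the span of $e_1,\dots,e_m$. For $u\in\RR$, let $y(u)$ be the flag given by
$$y(u)_m=E_m\quad(m\neq k),\qquad y(u)_k=E_{k-1}+\RR(e_k+ue_{k+1}).$$
Choose $Y=\diag(Y_1,\dots,Y_n)$ in $\fa$ with $Y_k=Y_{k+1}$ and $Y_m>Y_{m+1}$ for $m\neq k$. The group $A/\Delta$ is compact, so there are $t_N\to+\infty$ and $\delta_N\in\Delta$ such that $\delta_N\exp(-t_NY)\to1$. Among the sets $S$ with $m$ elements, the sum $\sum_{i\in S}Y_i$ is maximal only at $\{1,\dots,m\}$ if $m\neq k$, and only at $I$ and $J$ if $m=k$. Reading Pl\"ucker coordinates, we obtain
$$\delta_Nx\longrightarrow y(u_0),\qquad u_0=p_J/p_I.$$
Now $\delta\,y(u_0)=y(\chi_{k+1,k}(\delta)u_0)$, and $\chi_{k+1,k}(\Delta)$ is dense in $\RR_{>0}$. Thus $y(u)\in L_\Gamma$ for every $u$ with the sign of $u_0$.

The subspace $y(u)_k$ meets $x_{n-k}$ non-trivially exactly when $\ell_I+u\ell_J=0$, that is, when $u$ equals $u_1=-\ell_I/\ell_J$. By Step 1,
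$$u_0/u_1=-c_J/c_I>0.$$
So $L_\Gamma$ contains a neighborhood of $y(u_1)$ in its $k$-circle.

\medskip\noindent
\underline{Step 3:} {\it Expansion of the arc.} Let $b_1,\dots,b_n$ be eigenvectors of $\gamma$, with eigenvalues $|\lambda_1|>\dots>|\lambda_n|$. Then $\gamma^+_m$ is spanned by $b_1,\dots,b_m$, and $x_{n-m}$ by $b_{m+1},\dots,b_n$. Each $E_m$ is a complement of $x_{n-m}$, so $\gamma^NE_m\to\gamma^+_m$. For the same reason, $E_{k+1}$ contains vectors
$$w\in b_k+x_{n-k-1},\qquad w'\in b_{k+1}+x_{n-k-1}$$
(with the convention $x_0=0$), and these form a basis of $E_{k+1}$ modulo $E_{k-1}$. Since $w'\in x_{n-k}$, we have $y(u_1)_k=E_{k-1}+\RR w'$.

Let $s\in\RR$ and $s_N=s(\lambda_{k+1}/\lambda_k)^N$. Let $z_N$ be the flag of the $k$-circle of $y(u_1)$ whose $k$-dimensional subspace is $E_{k-1}+\RR(w'+s_Nw)$. As $s_N\to0$, Step 2 shows that $z_N\in L_\Gamma$ for large $N$. Moreover
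$$\lambda_{k+1}^{-N}\gamma^N(w'+s_Nw)=\lambda_{k+1}^{-N}\gamma^Nw'+s\lambda_k^{-N}\gamma^Nw\longrightarrow b_{k+1}+sb_k.$$
Hence $\gamma^Nz_N$ converges to the flag of the $k$-circle of $\gamma^+$ whose $k$-dimensional subspace is $\gamma^+_{k-1}+\RR(b_{k+1}+sb_k)$. Since $s$ is arbitrary and $L_\Gamma$ is closed, $L_\Gamma$ contains this whole circle.

\medskip
The set of flags whose $k$-circle lies in $L_\Gamma$ is thus a non-empty closed $\Gamma$-invariant subset of $L_\Gamma$. By minimality it equals $L_\Gamma$, and this holds for every $k$. Any two flags are joined by a finite chain of such circles, so $L_\Gamma=\FF$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeA}]
${\it 1)}\Rightarrow{\it 2)}$ By Proposition \ref{connected} the graph of $\Delta$ is disconnected, and Lemma \ref{graph} applies.\\
${\it 2)}\Rightarrow{\it 3)}$ This follows from Lemma \ref{graph} and Proposition \ref{disconnected}.\\
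${\it 3)}\Rightarrow{\it 1)}$ Take the group generated by $\Delta$ and a partner.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
Suppose that $\Lambda$ is commensurable with $\mathrm{SU}(h,\mathcal O_L)$. Let $\varepsilon>1$ be a unit of $L$ of relative norm one. In an orthogonal basis for $h$, the matrices $\diag(\varepsilon^{m_1},\dots,\varepsilon^{m_n})$, with $m_i\in\ZZ$ and $\sum m_i=0$, preserve $h$. They form a group which has a subgroup of finite index in $\Lambda$. This subgroup satisfies condition 2) of Theorem \ref{typeA}, so it has a partner in $\Lambda$.

Conversely, suppose that a Zariski dense subgroup of $\Lambda$ has a periodic flat and does not act minimally on $\FF$. By Theorem \ref{typeA}, $\Lambda$ contains a conjugate $\delta$ of a homology. We use the classification of the lattices of $\SL(n,\RR)$ (see \cite{Morris}). Up to automorphism and commensurability, $\Lambda$ lies in an order of a central simple $k$-algebra $D$ of degree $n$, where $k\subset\RR$ and $D\otimes_k\RR=\mathrm M_n(\RR)$. There are two cases. Either $k=\QQ$, or $k=L$ is a field as in the introduction and $\Lambda$ is the integral special unitary group of an involution of the second kind, definite at the complex places.

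Replace $\delta$ by a power lying in this order. Its characteristic polynomial $(X-a)^{n-1}(X-b)$ has coefficients in $\mathcal O_k$, with $a\neq b$ positive and $a^{n-1}b=1$. The two multiplicities differ, so $a$ and $b$ belong to $\mathcal O_k$. If $k=\QQ$, this forces $a=b=1$, a contradiction; in particular $\Lambda\neq\SL(n,\ZZ)$. So $k=L$. The element $(\delta-a)/(b-a)$ of $D$ is an idempotent of reduced rank one. Hence $D\simeq\mathrm M_n(L)$, and $\Lambda$ is of Hermitian type.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Benoist} Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires, {\it Geom. Funct. Anal.} 7 (1997), 1--47.

\bibitem{CSD} J. W. S. Cassels and H. P. F. Swinnerton-Dyer, On the product of three homogeneous linear forms and indefinite ternary quadratic forms, {\it Philos. Trans. Roy. Soc. London Ser. A} 248 (1955), 73--96.

\bibitem{DGK1} J. Danciger, F. Gu\'eritaud and F. Kassel, Convex cocompactness in pseudo-Riemannian hyperbolic spaces, {\it Geom. Dedicata} 192 (2018), 87--126.

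\bibitem{DGK2} J. Danciger, F. Gu\'eritaud and F. Kassel, Combination theorems in convex projective geometry, preprint, 2024.

\bibitem{DH} S. Dey and S. Hurtado, Remarks on discrete subgroups with full limit sets in higher rank Lie groups, arXiv:2405.10209.

\bibitem{DKT} S. Douba, D. Kubrak and K. Tsouvalas, Ping-pong in the projective plane over a nonarchimedean field, arXiv:2505.13639.

\bibitem{Ferte} D. Ferte, Weyl chamber flow on irreducible quotients of products of $\mathrm{PSL}(2,\RR)$, arXiv:math/0405224.

\bibitem{KDK} M. Kapovich, A. Detinko and A. Kontorovich, List of problems on discrete subgroups of Lie groups and their computational aspects, {\it Contemp. Math.} 783 (2023).

\bibitem{LW} E. Lindenstrauss and B. Weiss, On sets invariant under the action of the diagonal group, {\it Ergodic Theory Dynam. Systems} 21 (2001), 1481--1500.

\bibitem{Margulis} G. A. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

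\bibitem{Morris} D. Witte Morris, {\it Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem{Mostow} G. D. Mostow, {\it Strong rigidity of locally symmetric spaces}, Ann. of Math. Studies 78, Princeton University Press, 1973.

\bibitem{PlR} V. Platonov and A. Rapinchuk, {\it Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{PR} G. Prasad and M. S. Raghunathan, Cartan subgroups and lattices in semi-simple groups, {\it Ann. of Math.} 96 (1972), 296--317.

\bibitem{Soifer} G. Soifer, article MR2999365, as reported in \cite{DKT}; see also \cite{DH}.

\end{thebibliography}

\end{document}
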